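\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}


\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\re}{{\mathbb R}}
\newcommand{\lo}{\rightarrow}
\newcommand{\sm}{\setminus}
\newcommand{\black}{{\blacksquare}}
\newcommand{\supp}{{\rm supp}\,}

\begin{document}

\title{\bf $p$-adic actions on low dimensional ANRs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $p$-adic integers $A_p$ act freely on compacta of every dimension. We show that in low
dimensions such actions are excluded by local contractibility, without any manifold structure.
All ANRs are locally compact and homology is taken with coefficients in $\z_p=\z/p\z$.
\\
{\bf Theorem (A).} A locally compact group acting freely on a non-empty ANR of $\dim \leq 2$
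is a Lie group. $\black$

For actions that need not be free we prove
\\
{\bf Theorem (B).} If $A_p$ acts on an ANR $X$ with $\dim_{\z_p} X\leq 2$ then the support of
every $2$-dimensional homology class of $X$ is pointwise fixed by an open subgroup, and every
point $x$ with $H_2(X,X\sm x)\neq 0$ has a finite orbit. $\black$
\\
{\bf Theorem (C).} $A_p$ cannot act effectively on a connected finite dimensional ANR which is a
homology $n$-manifold over $\z_p$ with $n\leq 3$. $\black$

In particular we get a new proof of Pardon's theorem that the Hilbert-Smith conjecture holds
for $3$-manifolds. All three results come from the following consequence of the
Herfort-Zalesskii theorem on virtually free pro-$p$ groups.
\\
{\bf Theorem (D).} Let $A_p$ act on an ANR and let $\gamma$ be a loop in an open set $N$. Then for
every sufficiently small open subgroup $G$ and every $G$-invariant open set $U\supset N$ with
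$H_2(U)=0$, the class of $\gamma$ in $H_1(U)$ is either zero or detected by a $G$-invariant
homomorphism $H_1(U)\lo\z_p$. $\black$
\end{abstract}

\begin{section}{Introduction}

Let $p$ be a prime, $A_p$ the group of $p$-adic integers and $\z_p=\z/p\z$. According to the
Hilbert-Smith conjecture, $A_p$ admits no effective action on a connected manifold. This is
classical in dimensions $\leq 2$ \cite{montgomery-zippin} and was proved by Pardon \cite{pardon}
in dimension $3$. A proof for topological manifolds of all dimensions appears in the recent
preprint \cite{openai}.

On general compacta (compact metric spaces) $p$-adic actions are abundant. Dranishnikov
\cite{dranishnikov} constructed free actions on all the Menger compacta $\mu^n$. The jump of
dimension by $2$, which Yang \cite{yang} derived for a hypothetical action on a manifold, was
realized on compacta by Raymond and Williams \cite{raymond-williams}. Levin \cite{levin} proved
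that every compactum $Y$ with $2\leq \dim Y<\infty$ and $\dim_{\z[\frac{1}{p}]}Y=1$ is the orbit
space of a free $p$-adic action on a compactum of smaller dimension.

This leaves the question of which properties of a manifold are responsible for the absence of
$p$-adic actions. The natural candidates are local contractibility and local homology. Edwards
\cite{edwards} conjectured that the free set of a Cantor group action on a Euclidean neighborhood
retract is a homology $Z$-set, which would rule out free actions on such spaces. In this paper we
rule them out in dimensions $\leq 2$, and we treat homology manifolds over $\z_p$ in
dimensions $\leq 3$.

By an ANR we mean a locally compact separable metrizable absolute neighborhood retract. Actions are
continuous. Homology is singular, cohomology of spaces is \v{C}ech unless stated otherwise, and
omitted coefficients are $\z_p$. The cohomological dimension of $X$ over $\z_p$ is denoted by
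$\dim_{\z_p}X$; it does not exceed $\dim X$.

\begin{theorem}
\label{free}
A locally compact group acting freely on a non-empty ANR of $\dim \leq 2$ is a Lie group.
\end{theorem}

A $2$-dimensional compactum is an ANR if and only if it is $LC^2$, and the $LC^1$ compactum
$\mu^2$ shows that $LC^2$ cannot be weakened to $LC^1$. Note also that a $2$-dimensional ANR may
contain no disc at all \cite{borsuk}. Freeness cannot be replaced by effectiveness, since $A_p$ acts
effectively on the dendrite obtained by adding the ends to the rooted $p$-ary tree. However, an
action can be non-periodic only where the space carries no $2$-cycles. For an open set
$W\subset X$ and $z\in H_2(X,W)$, let $\supp z$ be the set of the points $x\in X\sm W$ for which the
image of $z$ in $H_2(X,X\sm x)$ is non-zero.

\begin{theorem}
\label{support}
Let $A_p$ act on an ANR $X$ with $\dim_{\z_p}X\leq 2$, let $W\subset X$ be open (not necessarily
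invariant) and let $z\in H_2(X,W)$. Then for every compact $C\subset X\sm \overline W$ the set
$C\cap\supp z$ is pointwise fixed by an open subgroup of $A_p$. In particular

(i) every point $x$ with $H_2(X,X\sm x)\neq 0$ has a finite orbit, and

(ii) if $X$ is compact and is covered by the supports of the elements of $H_2(X)$ then the action
is not effective.
\end{theorem}

A finite dimensional ANR $M$ is a homology $n$-manifold over $\z_p$ if
$H_*(M,M\sm x)\cong H_*(\re^n,\re^n\sm 0)$ for every $x\in M$. For $n=3$ such a space may again
contain no disc \cite{daverman-walsh}.

\begin{theorem}
\label{manifold}
$A_p$ cannot act effectively on a connected finite dimensional ANR which is a homology
$n$-manifold over $\z_p$ with $n\leq 3$.
\end{theorem}

For topological manifolds this is Pardon's theorem. Our proof uses no embedded surfaces and no
$3$-manifold topology beyond duality over the single field $\z_p$. The common source of Theorems
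\ref{free}, \ref{support} and \ref{manifold} is the following statement, which has no restriction
on the dimension.

\begin{theorem}
\label{loop}
Let $A_p$ act on an ANR $X$ and let $\gamma$ be a loop in an open set $N\subset X$. Then every
sufficiently small open subgroup $G$ of $A_p$ has the following property. If $U\supset N$ is a
$G$-invariant open set with $H_2(U)=0$ then $[\gamma]\in H_1(U)$ is fixed by $G$, and either
$[\gamma]=0$ or some $G$-invariant homomorphism $H_1(U)\lo \z_p$ does not vanish on $[\gamma]$.
\end{theorem}

Call an element of a $G$-module a {\em norm} if it has the form $e+ge+\dots+g^{p-1}e$ with $g\in G$.
Invariant homomorphisms to $\z_p$ vanish on norms, so in Theorem \ref{loop} the class $[\gamma]$
cannot be a non-zero norm. We obtain contradictions by making $\gamma$ link a non-trivial orbit in
dimension $2$, and the preimage of an arc of the orbit space in dimension $3$.

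Playing a norm against a class that small transformations cannot move is the classical idea behind
Newman's theorem and Smith theory, see \cite{borel}. Our scheme also follows that of
\cite{pardon}, where a $p$-adic action is turned into a finite cyclic group of mapping classes of a
surface, which is then realized geometrically. In place of a surface group we use a finitely
generated free pro-$p$ group, and the realization is supplied by a theorem of Herfort and Zalesskii
\cite{herfort-zalesskii}.

The condition $H_2(U)=0$ is what confines the applications to low dimensions. We prove nothing
about general ANRs of $\dim\geq 3$, and the first cases that the method does not reach are the
following.

\begin{problem}
Can $A_p$ act freely on a $3$-dimensional compact ANR? Can it act effectively on a connected ANR
homology $4$-manifold over $\z_p$?
\end{problem}

We write $V\Subset V'$ if the closure of $V$ is compact and lies in $V'$, and we say that $V$ is
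contractible in $V'$ if the inclusion $V\lo V'$ is null-homotopic. We use the standard facts
\cite{borsuk, hu} that open subsets of ANRs are ANRs, that ANRs are locally contractible, and that a
map sufficiently close to a given map of a compactum to an ANR is joined to it by a small homotopy.
\end{section}

\begin{section}{Auxiliary facts on pro-$p$ groups}

Consider profinite spaces $V$ and $E$ (vertices and oriented edges) with continuous maps
$d_0,d_1:E\lo V$. They form a pro-$p$ tree if the sequence
$$0\lo \z_p[[E]]\stackrel{\partial}{\lo}\z_p[[V]]\lo\z_p\lo 0$$
is exact. Here $\z_p[[\,\cdot\,]]$ stands for the free profinite vector space over the field $\z_p$
and $\partial e=d_1e-d_0e$. We need the following results.

\begin{enumerate}[label={(\arabic*)}]
\item \cite[Chapter I, \S\S 3, 4]{serre}
\label{serre}
A pro-$p$ group is free if and only if its second continuous cohomology with coefficients in $\z_p$
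vanishes. Closed subgroups of free pro-$p$ groups are free. In particular free pro-$p$ groups are
torsion free.

\item (Herfort-Zalesskii \cite{herfort-zalesskii})
\label{hz}
A finitely generated pro-$p$ group with an open free pro-$p$ subgroup is the fundamental pro-$p$
group of a finite graph of finite $p$-groups. Hence \cite[Chapter 6]{ribes} it acts continuously on
a pro-$p$ tree with finite stabilizers and finitely many orbits of vertices and edges.

\item \cite[Chapter 4]{ribes}
\label{fixed-tree}
The vertices and edges fixed by a finite $p$-group acting on a pro-$p$ tree form a non-empty
pro-$p$ tree.
\end{enumerate}

The next lemma is a homological form of the fact that the fixed subgroup of a finite $p$-group of
automorphisms of a free pro-$p$ group is a free factor, see \cite{scheiderer, herfort-zalesskii}.

\begin{lemma}
\label{free-pro-p}
Let a finite $p$-group $Q$ act by continuous automorphisms on a finitely generated free pro-$p$ group
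$P$, and let $\gamma\in P$ be fixed by $Q$. If some continuous homomorphism $\phi:P\lo\z_p$ does not
vanish on $\gamma$ then some $Q$-invariant homomorphism $P\lo \z_p$ does not vanish on $\gamma$.
\end{lemma}
{\bf Proof.} By \ref{hz} the group $P\rtimes Q$ acts on a pro-$p$ tree $(V,E)$ with finite stabilizers
and finitely many orbits. Since $P$ is torsion free it acts freely, and $V/P$ and $E/P$ are finite.
By \ref{fixed-tree} there is a vertex $v$ fixed by $Q$.

For $h\in P$ let $c(h)\in\z_p[[E]]$ be the unique chain with $\partial c(h)=hv-v$, and let
$\bar c(h)$ be its image in $\z_p[E/P]$. By uniqueness $c(hh')=c(h)+hc(h')$ and
$c(qhq^{-1})=qc(h)$ for $q\in Q$. Thus $\bar c:P\lo\z_p[E/P]$ is a $Q$-equivariant homomorphism.

Since $V$ is a finite union of free $P$-orbits, there is a continuous function $u:V\lo\z_p$ with
$u(hw)=u(w)+\phi(h)$ for all $h\in P$ and $w\in V$. Extend it linearly and continuously to
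$\z_p[[V]]$. The functional $u\circ\partial$ is $P$-invariant, so it factors through $\z_p[E/P]$,
and it sends $c(\gamma)$ to $\phi(\gamma)\neq 0$. Hence $\bar c(\gamma)\neq 0$.

As $\gamma$ commutes with $Q$, both $v$ and $\gamma v$ are fixed by $Q$. By \ref{fixed-tree} and the
uniqueness of $c(\gamma)$ we get $c(\gamma)\in\z_p[[E^Q]]$, where $E^Q$ is the set of the edges fixed
by $Q$. Therefore $\bar c(\gamma)$ has a non-zero coefficient at an element of $E/P$ fixed by $Q$.
The coefficient of $\bar c$ at this element is the required homomorphism. $\black$

\begin{proposition}
\label{discrete}
Let $\pi$ be a discrete group with $H^2(\pi;\z_p)=0$, and let $G\cong A_p$ act on $\pi$ by
automorphisms so that every element has an open stabilizer. If $\gamma\in\pi$ is fixed by $G$ and is
non-zero in $H_1(\pi;\z_p)$ then some $G$-invariant homomorphism $\pi\lo\z_p$ does not vanish on
$\gamma$.
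\end{proposition}
{\bf Proof.} Suppose not. Then $\gamma$ vanishes in the $G$-coinvariants of $H_1(\pi;\z_p)$, so it is
a finite product of elements of the forms $\alpha^p$, $[\alpha,\beta]$ and $\alpha^{-1}g(\alpha)$
with $\alpha,\beta\in\pi$ and $g\in G$. Let $\pi_0$ be generated by the $G$-orbits of all the
elements $\alpha,\beta$ occurring in this product. These orbits are finite. Hence $\pi_0$ is a finitely
generated invariant subgroup on which $G$ acts through a finite quotient $Q$. It contains $\gamma$,
and every invariant homomorphism $\pi_0\lo\z_p$ vanishes on $\gamma$.

Let $\hat\pi$ be the pro-$p$ completion of $\pi$ and consider a central extension
$1\lo\z_p\lo \Pi\lo\hat\pi\lo 1$ of pro-$p$ groups. Since $H^2(\pi;\z_p)=0$, the homomorphism
$\pi\lo\hat\pi$ lifts to $\Pi$. The lift extends over $\hat\pi$ and splits the extension. By
\ref{serre}, $\hat\pi$ is a free pro-$p$ group and so is the closure $P$ of the image of $\pi_0$ in
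$\hat\pi$.

Every element of $G$ induces a continuous automorphism of $\hat\pi$ preserving $P$, and this defines
an action of $Q$ on the finitely generated pro-$p$ group $P$. A homomorphism $\pi\lo\z_p$ not
vanishing on $\gamma$ extends continuously over $\hat\pi$. So Lemma \ref{free-pro-p} applies to the
image of $\gamma$ in $P$. It yields an invariant homomorphism $\pi_0\lo P\lo\z_p$ not vanishing on
$\gamma$, a contradiction. $\black$
\end{section}

\begin{section}{Proof of Theorem \ref{loop}}

Let $x_0$ be the base point of $\gamma$. Take open neighborhoods $D_0\Subset D_1\subset N$ of $x_0$
with $D_0$ connected and $D_1$ contractible in $N$. Every sufficiently small open subgroup $G$
satisfies:

(a) $Gx_0\subset D_0$ and $GD_0\subset D_1$;

(b) for every $g\in G$ the loop $g\gamma$ is homotopic to $\gamma$ in $N$ by a homotopy keeping the
base point in $D_0$.

Fix such a $G$. By (a) the open invariant set $D=GD_0$ is connected, and every loop in $D$ is
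null-homotopic in $N$.

Let $U\supset N$ be open and $G$-invariant with $H_2(U)=0$. The component $U_0$ of $U$ containing $D$
is invariant and $H_1(U_0)$ is a direct summand of the $G$-module $H_1(U)$. So we may assume that $U$
is connected. Put $\pi=\pi_1(U,x_0)$. Since $H_2(U)$ maps onto $H_2(\pi;\z_p)$ we have
$H^2(\pi;\z_p)=0$.

For $g\in G$ choose a path $\delta_g$ in $D$ from $x_0$ to $gx_0$, and for a loop $\alpha$ at $x_0$
set
$$g*\alpha=\delta_g\cdot g\alpha\cdot\delta_g^{-1}.$$
The class of $g*\alpha$ in $\pi$ does not depend on the choice of $\delta_g$. Since
$\delta_g\cdot g\delta_h$ is a path in $D$ from $x_0$ to $ghx_0$, we obtain an action of $G$ on $\pi$
by automorphisms. It induces the usual action on $H_1(U)=H_1(\pi;\z_p)$.

For a given loop $\alpha$ and $g$ close enough to the identity, $g\alpha$ is homotopic to $\alpha$ in
$U$ by a homotopy keeping the base point in $D$. Hence every element of $\pi$ has an open
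stabilizer. By (b) the class of $\gamma$ is fixed by the whole of $G$. Now the theorem follows from
Proposition \ref{discrete}. $\black$
\end{section}

\begin{section}{Proof of Theorem \ref{support}}

\begin{lemma}
\label{dim-two}
Let $X$ be an ANR with $\dim_{\z_p}X\leq 2$. Then

(i) $H_3(X,V)=0$ for every open $V\subset X$;

(ii) $H_2(V)=0$ for every open $V$ that is contractible in $X$;

(iii) if $\dim_{\z_p}X=2$ then $H_2(X,X\sm x)\neq 0$ for some $x\in X$.
\end{lemma}
{\bf Proof.} (i) An element of $H_3(X,V)$ comes from a compact pair $(K,L)\subset(X,V)$. The singular
and \v{C}ech cohomologies of the ANR pair $(X,V)$ agree. Hence the restriction to $(K,L)$ in the third
singular cohomology factors through the \v{C}ech group $H^3(K,L)=0$. So every cohomology class
vanishes on our element, and the element is $0$.

(ii) This follows from (i) and the exact sequence of the pair $(X,V)$.

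(iii) There is an open set $O$ with $H^2_c(O)\neq 0$. This group is the direct limit of the groups
$H^2(X,X\sm K)$ over the compact sets $K\subset O$. Hence for some compact $K$ there is
$0\neq z\in H_2(X,X\sm K)$. If $K$ is a finite union of compact sets $K_i$ then, by (i), the
Mayer-Vietoris sequence and induction, the homomorphism
$H_2(X,X\sm K)\lo\bigoplus_i H_2(X,X\sm K_i)$ is injective. If $z$ vanished in $H_2(X,X\sm x)$ for
every $x\in K$ then, since singular chains have compact carriers, every $x$ would have a compact
neighborhood $K_x$ in $K$ with $z$ vanishing in $H_2(X,X\sm K_x)$. Finitely many sets $K_x$ cover $K$,
so we would get $z=0$. $\black$
\\\\
{\bf Proof of Theorem \ref{support}.} It suffices to find, for every $x\in X\sm\overline W$, a
neighborhood $O$ of $x$ and an open subgroup $G$ fixing $O\cap\supp z$ pointwise. Take open
neighborhoods
$$O\Subset O_1\Subset B_0\subset B_1\Subset B_2$$
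of $x$ such that $\overline{O_1}$ misses $W$, $B_0$ is contractible in $B_1$, and $B_2$ is
contractible in $X$. By Lemma \ref{dim-two} every open subset of $B_2$ has $H_2=0$.

Put $N=B_0\sm\overline{O_1}$ and let $z_0$ be the image of $z$ in
$H_2(X,X\sm\overline{O_1})\cong H_2(B_0,N)$. Write $\partial z_0=[\gamma_1]+\dots+[\gamma_m]$ with
loops $\gamma_i$ in $N$. Each $\gamma_i$ bounds a singular disc in $B_1$, which defines a class
$d_i\in H_2(B_1,N)$. Since $H_2(B_1)=0$, the image of $z_0$ in $H_2(B_1,N)$ is $d_1+\dots+d_m$.

Take an open subgroup $G$ so small that $GO\subset O_1$, $GB_1\subset B_2$, and the conclusion of
Theorem \ref{loop} holds for $N$ and each $\gamma_i$. Put $B=GB_1$.

Let $y\in O\cap\supp z$, $S=Gy$ and $U=B\sm S$. Then $U$ is open and $G$-invariant, $N\subset U$ and
$H_2(U)=0$. Since $y\in\supp z$, some $d_i$ has a non-zero image in
$H_2(B,B\sm y)\cong H_2(X,X\sm y)$. So its image $d$ in $H_2(B,U)$ is non-zero. As $H_2(B)=0$, the
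equivariant homomorphism $\partial:H_2(B,U)\lo H_1(U)$ is injective. Hence
$[\gamma_i]=\partial d\neq 0$ in $H_1(U)$. By Theorem \ref{loop} the class $[\gamma_i]$ is fixed by
$G$, and therefore so is $d$.

Suppose that $y$ is not fixed by $G$. Then its stabilizer in $G$ lies in the subgroup $pG$ of index
$p$. Let $g$ be a topological generator of $G$ and $S_0=(pG)y$. The orbit $S$ is the disjoint union
of the compact sets $g^jS_0$, $0\leq j<p$, and
$$H_2(B,B\sm S)\cong\bigoplus_{j=0}^{p-1}H_2(B,B\sm g^jS_0).$$
The element $g$ permutes the summands cyclically. Since $d$ is fixed by $g$, we get
$d=e+ge+\dots+g^{p-1}e$, where $e$ is the component of $d$ with $j=0$. Thus $[\gamma_i]$ is a
non-zero norm, which contradicts Theorem \ref{loop}. This proves the first assertion.

Every element of $H_2(X,X\sm x)$ comes from $H_2(X,W)$ for some open $W$ with $x\notin\overline W$,
and (i) follows. If $X$ is compact then $H_2(X)$ is finite. Applying the first assertion with
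$W=\emptyset$ and $C=X$ to each element of $H_2(X)$ we get (ii). $\black$
\end{section}

\begin{section}{Proof of Theorem \ref{free}}

Let a locally compact group $\Gamma$ act freely on a non-empty ANR $X$ with $\dim X\leq 2$.

{\bf $\Gamma$ contains no copy of $A_p$ for any prime $p$.} Otherwise put $k=\dim_{\z_p}X$ and let
$A_p$ act on $X'=X\times\re^{2-k}$ through the first factor. This is a free action on an ANR with
$\dim_{\z_p}X'=2$. By (iii) of Lemma \ref{dim-two} and (i) of Theorem \ref{support} it has a finite
orbit, which is impossible.

{\bf Some neighborhood $\Omega$ of the identity contains no subgroup of prime order.} This is a
standard argument. Fix $x\in X$ and take open neighborhoods
$$O_0\Subset O'_0\subset O_1\Subset O'_1\subset O_2\Subset O'_2\subset O_3=X$$
of $x$ with $O'_i$ contractible in $O_{i+1}$. Choose $\Omega$ so that $\Omega O_i\subset O'_i$ for
$i=0,1,2$. Suppose that $C\subset\Omega$ is a subgroup of prime order $p$.

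Let $C$ act on the unit sphere $S^3\subset{\mathbb C}^2$ by multiplication by the $p$-th roots of unity.
There is an invariant cell structure on $S^3$ with one orbit of cells in each dimension. We construct
an equivariant map $S^3\lo X$ over the skeleta. Send one vertex to $x$ and extend equivariantly, so
that the $0$-skeleton goes to $O'_0$. If the $i$-skeleton goes to $O'_i$, extend the map over one
$(i+1)$-cell as a map to $O_{i+1}$, and then equivariantly over the others. For $i\leq 1$ the
$(i+1)$-skeleton then goes to $O'_{i+1}$, so the induction reaches the $3$-cells.

It follows that the classifying map $S^3/C\lo K(C,1)$ factors up to homotopy through $X/C$. This map
is non-trivial on the third cohomology with coefficients in $\z_p$. But $X\lo X/C$ is a covering, so
$\dim X/C\leq 2$ and $H^3(X/C)=0$, a contradiction.

{\bf $\Gamma$ is a Lie group.} A non-trivial compact group contains a non-trivial compact abelian
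subgroup. The character group of this subgroup has a non-zero homomorphism to $\q/\z$, and hence a
quotient isomorphic to $\z_p$ or to $\z_{p^\infty}$ for some $p$. By duality the subgroup contains
$\z_p$ or $A_p$. Thus $\Omega$ contains no non-trivial compact subgroup. By the Gleason-Yamabe theorem
\cite{montgomery-zippin} there are an open subgroup $\Gamma'$ of $\Gamma$ and a compact normal subgroup
$K\subset\Omega$ of $\Gamma'$ such that $\Gamma'/K$ is a Lie group. Since $K$ is trivial, $\Gamma$ is a
Lie group. $\black$
\end{section}

\begin{section}{Proof of Theorem \ref{manifold}}

Let $A_p$ act on a connected finite dimensional ANR $M$ which is a homology $n$-manifold over $\z_p$.
Multiplying by $\re^{3-n}$ we may assume that $n=3$. Then $M$ is a cohomology $3$-manifold over $\z_p$
and the following facts hold, see \cite[Chapter V, \S\S 9, 16]{bredon} and
\cite[Chapters I, II, V]{borel}.

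\begin{enumerate}[label={(M\arabic*)}]
\item (Duality)
\label{duality}
$M$ is locally orientable over $\z_p$. If $V\subset M$ is open and oriented and $K$ is closed in $V$
then $H_k(V,V\sm K)\cong H^{3-k}_c(K)$. This isomorphism is natural with respect to passing to a
smaller closed set, to inclusions of open sets and to orientation preserving homeomorphisms.

\item (Newman-Smith)
\label{newman}
A homeomorphism of $p$-power order of a connected open subset of $M$ is the identity if it fixes a
non-empty open set pointwise.
\end{enumerate}

By \ref{duality}, a compactum of $\dim\leq 1$ has a dense and connected complement in every connected
oriented open set. The main step is the following local statement.

\begin{proposition}
\label{local}
Every point $x\in M$ has a neighborhood that is pointwise fixed by an open subgroup of $A_p$.
\end{proposition}

Fix $x$ and a connected oriented open neighborhood $M_0\neq M$ of $x$. Since $M$ is connected, no
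non-empty open subset of $M_0$ is compact. Take connected open neighborhoods
$$B_1\Subset B_2\subset B_3\subset B_4\Subset M_0$$
of $x$ with $B_2$ contractible in $B_3$ and $B_3$ contractible in $B_4$.

\begin{lemma}
\label{hull}
Let $G$ be an open subgroup with $GB_1\subset B_2$ and $GB_4\subset M_0$. Then there is a
$G$-invariant open set $B$ such that $B_1\subset B\subset B_3$, $H_2(B)=0$ and $G$ preserves the
orientation of $B$.
\end{lemma}
{\bf Proof.} The open invariant set $W=GB_4$ is connected because $Gx\subset B_4$. It is not compact,
so $H_3(W)=0$ by \ref{duality}. The group $G$ acts on the orientations of $W$ through a homomorphism
to the multiplicative group of $\z_p$. This homomorphism is trivial because $G$ is divisible by $p-1$.

Put $B'=GB_1$ and $Y=W\sm B'$. Let $B$ be the union of $B'$ with all the compact sets that are open in
$Y$. Then $B$ is open and invariant.

Let $C$ be compact and open in $Y$. Its characteristic function is an element of
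$H^0_c(Y)\cong H_3(W,B')$. The image of this element in $H_3(W,B_3)\cong H^0_c(W\sm B_3)$ is zero,
since $H_2(B')\lo H_2(B_3)$ is trivial and $\partial : H_3(W,B_3)\lo H_2(B_3)$ is injective. This means
that $C\subset B_3$. Thus $B\subset B_3$, and $H_2(B)\lo H_2(W)$ is trivial.

In a locally compact Hausdorff space every compact component lies in a compact open set. Hence
$W\sm B$ is the union of the non-compact components of $Y$, and it has no non-empty compact open
subsets. So $H_3(W,B)\cong H^0_c(W\sm B)=0$ and $H_2(B)\lo H_2(W)$ is injective. Therefore
$H_2(B)=0$. $\black$
\\\\
{\bf Proof of Proposition \ref{local}.}

{\bf Step 1 (the loop).} Take an arc $\alpha_-$ in $M_0$ from $x$ to a point outside
$\overline{B_4}$. Since $M_0\sm\alpha_-$ is connected and dense in $M_0$, it contains an arc from a
point of $B_1$ to a point outside $\overline{B_4}$. Join the initial point of this arc to $x$ by an arc
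in $B_1$, and denote by $\alpha_+$ the union of the two arcs. Then $\alpha_-$ and $\alpha_+$ are
$1$-dimensional continua and $x\in\alpha_-\cap\alpha_+\subset B_1$.

Take compact neighborhoods $T_\pm\subset M_0$ of $\alpha_\pm$ with $T_-\cap T_+\subset B_1$, and put
$T=T_-\cup T_+$ and $N=B_1\sm T$. The function $f:T\sm B_1\lo\z_p$ equal to $0$ on $T_-\sm B_1$ and to
$1$ on $T_+\sm B_1$ is locally constant. Let $d\in H_2(B_1,N)$ be dual to its coboundary
$$\delta f\in H^1(T,T\sm B_1)=H^1_c(T\cap B_1).$$

The set $B_1\sm(\alpha_-\cup\alpha_+)$ is connected, so in this set $\partial d$ is homologous to a
single loop $\gamma$. Shrinking $T_\pm$ replaces $d$ by its natural image. Hence we may assume that the
loop and the homology lie in $N$, that is, $\partial d=[\gamma]$ in $H_1(N)$.

{\bf Step 2 (the subgroup).} Take connected open neighborhoods $V_\pm\Subset{\rm int}\,T_\pm$ of
$\alpha_\pm$, and an open neighborhood $O\subset V_-\cap V_+$ of $x$. Note that $O\subset B_1$. Let $G$
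be an open subgroup so small that the conclusion of Theorem \ref{loop} holds for $\gamma$ and $N$,
Lemma \ref{hull} applies, $Gx\subset O$ and $GV_\pm\subset T_\pm$. Replace $V_\pm$ by $GV_\pm$. These
sets are open, connected, invariant and contained in $T_\pm$. Let $B$ be given by Lemma \ref{hull}.

We claim that $G$ fixes $O$ pointwise. Suppose not. Then there is a non-empty connected open set
$O'\subset O$ containing no fixed point of $G$. Denote by $\rho:M\lo M/G$ the orbit map. It is open
and proper with $0$-dimensional fibers. By the Hurewicz theorem the preimage of an arc is a compactum
of $\dim\leq 1$.

{\bf Step 3 (an arc in the orbit space).} Take an arc $J_-$ in $\rho(V_-)$ from a point outside
$\rho(B)$ to a point of $\rho(O')$. The set $V_+\sm\rho^{-1}(J_-)$ is connected and dense in $V_+$, so
it contains a path from a point outside $\overline{B_4}$ to a point of $O'$. Hence there is an arc
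$J_+$ in $\rho(V_+)\sm J_-$ from a point outside $\rho(B)$ to a point of $\rho(O')$.

Since $\rho(O')$ is path connected, it contains an arc $J_0$ that joins $J_-$ to $J_+$ and meets them
only at its end points. From each end point of $J_0$ follow the corresponding arc $J_\pm$ towards its
end lying outside $\rho(B)$, and stop at the first point not in $\rho(B)$. We obtain an arc
$J\subset\rho(V_-\cup V_+)$ with end points $b_\pm\in\rho(V_\pm)\sm\rho(B)$. All its other points lie
in $\rho(B)$, and it has an interior point $b\in\rho(O')$.

Put
$$S=\rho^{-1}(J),\quad F_\pm=\rho^{-1}(b_\pm),\quad F=\rho^{-1}(b),\quad U=B\sm S.$$
Then $S\subset T$, $F_\pm\subset T_\pm\sm B_1$ and $S\sm B=F_-\cup F_+$. The orbit $F$ is not a
singleton. The set $U$ is open and $G$-invariant, and it contains $N$. By \ref{duality} there are
$G$-equivariant isomorphisms
$$H_k(B,U)\cong H^{3-k}(S,F_-\cup F_+).$$
By naturality, the image $d'\in H_2(B,U)$ of $d$ corresponds to $\delta f'$, where $f'$ is $0$ on $F_-$
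and $1$ on $F_+$. Also $\partial d'=[\gamma]$ in $H_1(U)$.

{\bf Step 4 ($H_2(U)=0$ and $[\gamma]\neq 0$).} The map $\rho:S\lo J$ is open and closed. Hence every
non-empty clopen subset of $S$ is mapped onto $J$, and so it meets both $F_-$ and $F_+$.

The first consequence is that $H_3(B,U)\cong H^0(S,F_-\cup F_+)=0$. Together with $H_2(B)=0$ this gives
$H_2(U)=0$. The second is that $f'$ has no locally constant extension over $S$, so $\delta f'\neq 0$
and $d'\neq 0$. Since $H_2(B)=0$, we get $[\gamma]=\partial d'\neq 0$ in $H_1(U)$.

{\bf Step 5 ($[\gamma]$ is a norm).} Let $S_\pm$ be the preimage of the subarc of $J$ between $b$ and
$b_\pm$. Consider the equivariant homomorphism
$$\Delta:\ H^0(F\cup F_+)\stackrel{\delta}{\lo}H^1(S_+,F\cup F_+)\cong H^1(S,S_-\cup F_+)
\lo H^1(S,F_-\cup F_+).$$
Write $\chi_A$ for the characteristic function of a set $A$. Then $\Delta(\chi_{F_+})=\delta f'$. The
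function $\chi_F+\chi_{F_+}$ is constant and extends over $S_+$, so $\Delta(\chi_F)=-\delta f'$.

Let $g$ be a topological generator of $G$ and let $F_0\subset F$ be an orbit of the subgroup $pG$.
Since $F$ is not a singleton, it is the disjoint union of the sets $g^jF_0$, $0\leq j<p$. Thus
$\chi_F$ is a norm, and hence so are $\delta f'$, $d'$ and $[\gamma]$.

By Steps 4 and 5, $H_2(U)=0$ and $[\gamma]$ is a non-zero norm in $H_1(U)$. This contradicts Theorem
\ref{loop}. $\black$
\\\\
{\bf Proof of Theorem \ref{manifold}.} By Proposition \ref{local} there is an open subgroup $G$ whose
fixed point set has a non-empty interior $M'$. Let $x\in\overline{M'}$. Then $x$ is fixed by $G$, so it
has arbitrarily small connected $G$-invariant open neighborhoods. By Proposition \ref{local}, $G$ acts
on one of them, say $O$, through a finite $p$-group. Since $G$ fixes the non-empty open set $O\cap M'$
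pointwise, \ref{newman} shows that it fixes $O$ pointwise. Hence $x\in M'$, and $M'$ is closed. As $M$
is connected, $M'=M$. Thus $G$ acts trivially and the action of $A_p$ is not effective. $\black$
\end{section}

\end{document}
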